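\documentclass[11pt]{amsart}
\usepackage{amsmath, amsfonts, amsthm, amssymb}
\usepackage{hyperref}
\usepackage[margin=1.2in]{geometry}

\newcommand{\kk}{\mathbf{k}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Proj}{\operatorname{Proj}}

\theoremstyle{plain}
\newtheorem{THM}{Theorem}
\newtheorem{COR}{Corollary}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Lem}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Cor}[Th]{Corollary}
\theoremstyle{definition}
\newtheorem{Ex}[Th]{Example}
\newtheorem{Def}[Th]{Definition}
\newtheorem{Rem}[Th]{Remark}

\begin{document}
\title{Undecidability and Newton-Okounkov bodies}
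\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether the Newton-Okounkov body of a big line bundle is a polytope, or whether its ring of sections has a SAGBI basis. This holds over every field, on one fixed smooth projective rational variety with one fixed flag. The proof attaches to certain Kac-Moody Weyl groups a variety with an invariant valuation, whose value semigroup lies over the imaginary cone, and then encodes counter machines in hyperplane sections of that cone. It follows that the degrees of finite SAGBI bases of rings of sections admit no computable bound, and that finite generation of the associated graded of a very ample line bundle along a fixed prime divisor is undecidable.
\end{abstract}

\maketitle

\noindent{\it Key words:} Newton-Okounkov body, SAGBI basis, toric degeneration, Weyl group, imaginary cone, counter machine.

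\noindent{\it Subject Classification:} 14C20, 14M25, 13P10, 20F55, 03D35.

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
Let $Y$ be a smooth projective variety and $L$ a big line bundle on $Y$. An ordered system of parameters at a point of $Y$ gives a lowest term valuation on the ring of sections $R(L)$, hence a value semigroup $S(L)$ and a Newton-Okounkov body $\Delta(L)$ (\cite{KK, LM}). The theory is most effective when $S(L)$ is finitely generated. In that case $\Delta(L)$ is a rational polytope, $R(L)$ has a finite SAGBI basis (a finite Khovanskii basis in the terminology of \cite{KM}), and $\Proj R(L)$ degenerates to a toric variety (\cite{And}). In this paper we show that there is no algorithmic criterion for this to happen, nor for $\Delta(L)$ to be a polytope.

Our starting point is the theorem of K. Kaveh that string polytopes are Newton-Okounkov bodies of flag varieties (\cite{Kav}). He extended the notion of a SAGBI basis (\cite{RS}, \cite[Chap. 11]{Stu}) to rings of sections, obtained such bases for spherical varieties, and recalled the problem of determining which algebras have one. Finite generation has since been established or characterized in other cases, for instance for certain flags on toric surfaces (\cite{AHKSW}). A big divisor with a finitely generated ring of sections has a rational simplex among its Newton-Okounkov bodies (\cite{AKL}). On the other hand, non-polyhedral bodies were constructed in \cite[Section 6.3]{LM} and \cite{KLM}. These examples leave open the possibility of a general procedure for recognizing the good cases.

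The main result rules this out (Theorem \ref{th-main}).

\begin{THM} \label{THM-main}
Let $\kk$ be any field and let $\cH \subset \ZZ_{\geq 0}$ be a nonempty recursively enumerable set. There exist a smooth projective rational variety $Y$, an ordered system of parameters at a point of $Y$, and line bundles $L', L''$, all defined over the prime field, with the following property. The line bundles $L_n = L' \otimes (L'')^{\otimes 4^n}$, $n \geq 0$, are big, and the following are equivalent:
\begin{enumerate}
\item[(a)] $n \in \cH$;
\item[(b)] $S(L_n)$ is finitely generated, that is, $R(L_n)$ has a finite SAGBI basis;
\item[(c)] $R(L_n)$ is finitely generated;
\item[(d)] $\Delta(L_n)$ is a rational polytope;
\item[(e)] $\Delta(L_n)$ is a polytope.
\end{enumerate}
\end{THM}

When $\cH$ is the halting set, each of (b)--(e) is undecidable. An algebra with a finite SAGBI basis for some valuation is finitely generated, so by (c) the problem stays undecidable if one is free to choose the valuation. We also obtain the following (Corollaries \ref{cor-bound} and \ref{cor-ample}).

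\begin{COR}
If $\cH$ is not recursive, no computable function of $n$ bounds the degrees needed to generate $S(L_n)$ for those $n$ for which it is finitely generated.
\end{COR}

\begin{COR} \label{COR-ample}
There are a smooth projective rational variety over $\QQ$ and a prime divisor $E$ on it for which the following problem is undecidable: given a very ample line bundle $A$, is the associated graded of $R(A)$, for the order of vanishing along $E$, finitely generated?
\end{COR}

The proof has two ingredients. The first resembles the description of the Newton-Okounkov body of a spherical variety as a polytope fibered over the moment polytope. The role of the moment cone is played by the closed imaginary cone $Z$ of an infinite Weyl group $W$. This is the closure of the union of the $W$-translates of a rational polyhedral cone $K$. For a class of Cartan matrices which we call {\it paired} we prove (Theorem \ref{th-semigroup}):

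\begin{THM} \label{THM-semigroup}
There are a smooth projective rational variety $X$, line bundles $D(m)$ indexed linearly by the root lattice, and a lowest term valuation on $X$, such that the value semigroup of $\bigoplus_m H^0(X, D(m))$ lies over $Z$, and its part over each cone $wK$ spans a rational polyhedral cone projecting onto $wK$.
\end{THM}

The point is that the valuation is invariant under birational involutions of $X$ which lift the simple reflections. The second ingredient concerns Weyl groups alone (Theorem \ref{th-machine} and Remark \ref{rem-cone}).

\begin{THM} \label{THM-cone}
For $\cH$ as above there are a paired Cartan matrix and rational linear forms $\ell', \ell''$ such that $Z \cap \ker(\ell' + 4^n \ell'')$ is polyhedral if and only if $n \in \cH$.
\end{THM}

The involutions we use are of a familiar kind. Their relation to Coxeter groups was developed by Cantat and Oguiso for Wehler varieties (\cite{CO}), and extended to Calabi-Yau complete intersections in \cite{Yan, LR}. The imaginary cone is due to Kac (\cite[Chap. 5]{Kac}), and its fractal boundary is studied in \cite{Dyer, DHR}. The action of simple reflections on linear forms is the numbers game of Mozes (\cite{Moz}). The idea that the intersection of a fractal with a linear subspace can encode a computation goes back to Dube (\cite{Dube}), who worked with iterated function systems. The passage from a polytope of line bundles to a single line bundle on a projective bundle is Cutkosky's (\cite{Cut}), and was applied to Newton-Okounkov bodies in \cite{LM}.

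We should say what is not proved here. Our algebras are specified by line bundles, not by lists of generators. We do not settle whether the existence of a finite SAGBI basis is decidable for a subalgebra of $\QQ[x_1, \ldots, x_d]$ given by generators, with a fixed term order. For very ample line bundles, Corollary \ref{COR-ample} treats only the first step of a flag.

Sections \ref{sec-val} and \ref{sec-cone} contain what we need about semigroups and imaginary cones. Sections \ref{sec-var} and \ref{sec-machine} are independent of each other, and are combined in Section \ref{sec-main}.

\medskip
\noindent{\bf Notation:}
\begin{itemize}
\item[-] $\kk$ is an arbitrary field. From now on line bundles are written additively.
\item[-] $R(L) = \bigoplus_{k \geq 0} H^0(Y, kL)$ is the ring of sections of a line bundle $L$ on $Y$.
\item[-] For a real vector $m$, $m \geq 0$ means that all coordinates are nonnegative, and $|m|$ is the Euclidean norm.
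\end{itemize}

\section{Valuations and value semigroups} \label{sec-val}
Let $Y$ be a projective variety containing an affine space, with ordered coordinates $x_1, \ldots, x_d$, as an open subset. For a nonzero polynomial $f$ let $v(f) \in \ZZ^d$ be the lexicographically smallest exponent occurring in $f$. This extends to a valuation on $\kk(Y)$, the {\it lowest term valuation}. It is the valuation of the flag formed by the closures of the subspaces $x_1 = \cdots = x_j = 0$. After trivializing a line bundle $L$ on the affine space, its sections become polynomials, and we put
$$S(L) = \{(k, v(f)) \mid k \geq 0,\ 0 \neq f \in H^0(Y, kL)\}.$$
The {\it Newton-Okounkov body} $\Delta(L)$ is the closed convex hull of the points $\lambda/k$ with $(k,\lambda) \in S(L)$ and $k>0$. It is compact (\cite{KK, LM}).

Homogeneous elements whose degrees and values generate $S(L)$ form a {\it SAGBI basis}. Such elements generate $R(L)$. Indeed, one can raise the value of any homogeneous element by subtracting a multiple of a monomial in them, and each degree contains only finitely many values. The same applies to multigraded algebras with finite dimensional pieces.

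\begin{Lem} \label{lem-fg}
If the convex cone spanned by a semigroup $S \subset \ZZ^s$ is spanned by finitely many elements of $S$, then $S$ is finitely generated.
\end{Lem}
\begin{proof}
We may assume $0 \in S$. Let $S'$ be the monoid generated by these elements and let $C$ be the cone. Then $\kk[C \cap \ZZ^s]$ is a finite module over the Noetherian ring $\kk[S']$, and hence so is its submodule $\kk[S]$.
\end{proof}

\section{Weyl groups and their imaginary cones} \label{sec-cone}
\subsection{Paired matrices}
Let $\cT$ be a finite set with at least two elements, and let $I = \cT \times \{+,-\}$. We call $\{\tau+, \tau-\} \subset I$ the {\it pair} $\tau$.

\begin{Def}
A symmetric integer matrix $(a_{ij})_{i,j \in I}$ is {\it paired} if:
\begin{enumerate}
\item[(i)] $a_{ii} = -2$ and $a_{\tau+,\tau-} = 2$;
\item[(ii)] $a_{ij} \geq 2|I| + 5$ whenever $i$ and $j$ lie in different pairs;
\item[(iii)] for all $i$ and $\tau$, at least one of $a_{i,\tau+}$, $a_{i,\tau-}$ is even.
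\end{enumerate}
The smallest of the entries in (ii) is denoted by $N_0$.
\end{Def}

Thus $(-a_{ij})$ is a symmetric generalized Cartan matrix, which we also call paired. Condition (iii) is used only in Section \ref{sec-var}. Let $V = \RR^I$ with standard basis $\rho_i$, and put
$$d_i(m) = \sum_j a_{ij} m_j, \qquad s_i(m) = m + d_i(m)\rho_i, \qquad \hgt(m) = \sum_i m_i.$$
The reflections $s_i$ generate the Weyl group $W$. It preserves $\ZZ^I$ and the form $\langle m, m' \rangle = \sum a_{ij} m_i m'_j$. Define the closed convex cones
$$K = \{m \geq 0 \mid d_i(m) \geq 0 \text{ for all } i\}, \qquad Z = \{m \mid wm \geq 0 \text{ for all } w \in W\}.$$
Let $K^\circ \subset K$ be defined by the strict inequalities. It contains $(1, \ldots, 1)$, so it is the interior of $K$. The vectors $\delta_\tau = \rho_{\tau+} + \rho_{\tau-}$ lie in $K$ and satisfy $\langle \delta_\tau, \delta_\tau \rangle = 0$.

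All off-diagonal entries are at least $2$, so for $m \geq 0$ we have
\begin{equation} \label{equ-dominant}
d_j(m) \leq 0 \quad \Longrightarrow \quad \sum_{l \neq j} m_l \leq m_j.
\end{equation}

\begin{Lem} \label{lem-two}
(1) Let $0 \neq m \geq 0$ and suppose $d_i(m) \leq 0$ and $d_j(m) \leq 0$ with $i \neq j$. Then $\{i,j\}$ is a pair $\tau$ and $m$ is a multiple of $\delta_\tau$. In particular $d_i(m) = d_j(m) = 0$.

(2) Let $m \in K^\circ$ and let $i_1, \ldots, i_k$ be a word in which consecutive letters differ. Then $m' = s_{i_1} \cdots s_{i_k} m$ satisfies $m' \geq 0$ and $d_{i_1}(m') < 0$. Consequently $wK \subset Z$ for all $w \in W$.
\end{Lem}
\begin{proof}
We have
$$d_i(m) + d_j(m) = (a_{ij}-2)(m_i + m_j) + \sum_{l \neq i,j} (a_{il} + a_{jl}) m_l.$$
In (1) this forces $m_l = 0$ for $l \neq i,j$, and $a_{ij} = 2$. Then $d_i(m) = -d_j(m) = 2(m_j - m_i)$ must vanish. Part (2) follows by induction on $k$: by (1), $d_{i_1}(m') < 0$ implies $d_i(m') > 0$ for every $i \neq i_1$, so $s_i$ increases the $i$-th coordinate and makes $d_i$ negative.
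\end{proof}

\subsection{Descents and the limit set}
A {\it descent} of $m \in Z$ is a finite or infinite word $i_1, i_2, \ldots$ in which consecutive letters differ, such that the vectors $m^0 = m$, $m^k = s_{i_k} m^{k-1}$ satisfy $d_{i_k}(m^{k-1}) \leq 0$ for all $k$. The heights $\hgt(m^k)$ are then non-increasing. The {\it blocks} of a descent are its maximal segments with all letters in one pair.

Let $\Lambda$ be the set of nonzero $m \in Z$ which have an infinite descent. Since the space of infinite words is compact, $\Lambda \cup \{0\}$ is closed.

\begin{Lem} \label{lem-descent}
Fix an infinite descent of $m \in \Lambda$.
\begin{enumerate}
\item If a block ends with $i_k$, then $\hgt(m^k) \leq (4/N_0) \hgt(m^{k-1})$.
\item If an infinite block in the pair $\tau$ begins with $i_{k+1}$, then $m^k$ is a multiple of $\delta_\tau$.
\item $\langle m, m \rangle = 0$.
\end{enumerate}
\end{Lem}
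\begin{proof}
(1) Let $j = i_{k+1}$. From $d_{i_k}(m^{k-1}) \leq 0$ we get $N_0 m^{k-1}_j \leq 2\hgt(m^{k-1})$. Also $m^k_j = m^{k-1}_j$, and $\hgt(m^k) \leq 2 m^k_j$ by \eqref{equ-dominant}.

(2) The form $d_{\tau+} + d_{\tau-}$ is a positive combination of the coordinates outside the pair. So it has a constant value $b \geq 0$ along the block. The numbers $c_l = d_{i_l}(m^{l-1}) \leq 0$, $l > k$, satisfy $c_{l+1} = c_l + b$. Hence $b = 0$ and $c_l$ is constant. The height changes by $c_l$ at each step and stays positive, so $c_l = 0$. Now apply Lemma \ref{lem-two}(1).

(3) We have $\langle m,m \rangle = \langle m^k, m^k \rangle$. Either $m^k \to 0$ by (1), or (2) applies.
\end{proof}

\begin{Lem} \label{lem-local}
Every rational point of $Z$ lies in some $wK$. Every nonzero point of $Z \setminus \Lambda$ has a neighborhood in $Z$ which is covered by finitely many cones $wK$.
\end{Lem}
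\begin{proof}
Starting from $m \in Z$, apply a reflection $s_i$ with $d_i < 0$ for as long as one exists. This produces a descent, and if it stops it stops at a point $m' \in K$. It stops when $m$ is integral, because the height is a decreasing nonnegative integer. It also stops when $m \notin \Lambda$.

Suppose $0 \neq m \notin \Lambda$. Then $m'$ is not a multiple of any $\delta_\tau$, since otherwise the descent could be continued forever in the pair $\tau$. By Lemma \ref{lem-two}(1), at most one $d_i$ vanishes at $m'$. If none does, the points of $Z$ near $m'$ lie in $K$. If $d_i(m') = 0$, then $s_i m' = m'$, and they lie in $K \cup s_iK$.
\end{proof}

In particular $Z$ is the closure of $\bigcup_w wK$, which is the closed imaginary cone of \cite[Chap. 5]{Kac}.

\begin{Prop}[Polyhedrality criterion] \label{prop-criterion} ~
\begin{enumerate}
\item If a linear subspace $B \subset V$ does not meet $\Lambda$, then $B \cap Z$ is covered by finitely many cones $wK$.
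\item Suppose $\langle \cdot, \cdot \rangle$ is definite on some three-dimensional subspace. Let $\Pi \subset V$ be a rational polytope of dimension $|I|-2$ which meets $K^\circ$ and whose affine span does not contain $0$. If $P = \Pi \cap Z$ contains a point $\xi$ with $\inf_{w \in W} \hgt(w\xi) = 0$, then $P$ is not a polytope.
\end{enumerate}
\end{Prop}
\begin{proof}
Part (1) follows from Lemma \ref{lem-local}, because $B \cap Z \cap \{\hgt = 1\}$ is compact.

For (2), note that $\dim P = \dim \Pi$. Suppose $P$ is a polytope and let $F$ be a facet. The linear span of $F$ has codimension $2$ in $V$, so it meets the definite subspace nontrivially. Hence $\langle m,m \rangle \neq 0$ at some relative interior point $m$ of $F$, and $m \notin \Lambda$ by Lemma \ref{lem-descent}(3). By Lemma \ref{lem-local}, a neighborhood of $m$ in $F$ is covered by finitely many sets $F \cap wK$. Each of them is a face of the rational polytope $\Pi \cap wK \subset P$, and one of them has the same dimension as $F$. So the affine span of $F$ is rational.

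It follows that the vertices of $P$ are nonzero rational points of $Z$. If $c$ is a common denominator of their coordinates, then $\hgt(wz) \geq 1/c$ for every vertex $z$ and every $w$. By convexity the same holds for $\xi$, a contradiction.
\end{proof}

\section{Complete intersections associated to a Cartan matrix} \label{sec-var}
\subsection{The variety and its valuation}
Fix a paired matrix. We define a finite set $\cA$ of {\it equations}, each $\alpha \in \cA$ having a multidegree $(\nu_{\alpha i})_{i \in I}$. Degrees which are not mentioned are zero.
\begin{itemize}
\item[-] For each $i$ there is an equation $\mathrm{Lin}_i$ of degree $1$ in $i$.
\item[-] For each $i$ there is an equation $Q_i$ of degree $2$ in $i$, and of degree $1$ in each $j$ for which $a_{ij}$ is odd.
\item[-] For each two-element subset $\{i,j\}$ there are $n_{ij}$ equations of degree $1$ in both $i$ and $j$. The number $n_{ij}$ is defined by
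$$a_{ij} = 5 \chi_{ij} + 2\sum_l \chi_{li}\chi_{lj} + 2 n_{ij},$$
where $\chi_{ij} \in \{0,1\}$ is the parity of $a_{ij}$.
\end{itemize}
By (i) and (iii), $n_{ij} = 1$ for a pair, and by (ii), $n_{ij} \geq 0$ in all other cases. Let $\cA_i = \{\alpha \mid \nu_{\alpha i} > 0\}$. In the following sum $Q_i$ contributes $\chi_{ij}$, $Q_j$ contributes $4\chi_{ij}$, and any other $Q_l$ contributes $2\chi_{li}\chi_{lj}$. Therefore
\begin{equation} \label{equ-cartan}
\sum_{\alpha \in \cA_i} \frac{2}{\nu_{\alpha i}}\, \nu_{\alpha j} = a_{ij} \qquad (j \neq i).
\end{equation}

Let $\PP_i$ be the projective space of dimension $|\cA_i|$ with homogeneous coordinates $u_{i0}$ and $u_{i\alpha}$, $\alpha \in \cA_i$. Let $\PP_\alpha$ be the projective space of all forms $F_\alpha$ of multidegree $(\nu_{\alpha i})$ on $\prod_i \PP_i$. Define
$$X = \Big\{ (u, F) \in \prod_{i \in I} \PP_i \times \prod_{\alpha \in \cA} \PP_\alpha \ \Big|\ F_\alpha(u) = 0 \text{ for all } \alpha \Big\}.$$
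The projection $X \to \prod_i \PP_i$ is a fiber product of projective bundles, each with fibers of positive dimension. So $X$ is smooth, projective and rational. Let $H_i$ and $H_\alpha$ be the pull-backs of the hyperplane bundles. Define a linear map $m \mapsto D(m)$ by
$$D(\rho_i) = \sum_{j \in I} a_{ij} H_j + \sum_{\alpha \in \cA_i} \frac{2}{\nu_{\alpha i}} H_\alpha.$$
In $D(m)$ the coefficient of $H_i$ is $d_i(m)$ and the coefficient of $H_{\mathrm{Lin}_i}$ is $2m_i$. All coefficients are nonnegative if $m \in K$, and positive if $m \in K^\circ$.

Single out the monomials $M^0_\alpha = \prod_i u_{i0}^{\nu_{\alpha i}}$ and $M^1_\alpha = \prod_i u_{i\alpha}^{\nu_{\alpha i}}$, and write
$$F_\alpha = c^0_\alpha M^0_\alpha + c^1_\alpha M^1_\alpha + \sum_M \epsilon_{\alpha M} M,$$
where $M$ runs over the remaining monomials. On the chart where all $u_{i0} = 1$ and all $c^1_\alpha = 1$, the equations express the $c^0_\alpha$ in terms of the other variables. This chart of $X$ is therefore an affine space with coordinates $\epsilon_{\alpha M}$ and $u_{i\alpha}$. Order them so that the $\epsilon$'s come first, and let $v$ be the lowest term valuation. Then $v(c^0_\alpha) = v(M^1_\alpha)$.

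We trivialize $H_i$ and $H_\alpha$ on the chart by $u_{i0}$ and $c^1_\alpha$. For an integer combination $D$ of these bundles, we regard $R_D = H^0(X, D)$ as a space of polynomials.

\subsection{Line bundles with nonnegative coefficients}
Let $\Gamma$ be the semigroup generated by the finitely many vectors $(\deg z, v(z))$, where $z$ is a homogeneous coordinate on some $\PP_i$ or $\PP_\alpha$ and $\deg z \in \ZZ^{I \sqcup \cA}$.

\begin{Lem} \label{lem-nef}
If $D$ has nonnegative coefficients and $0 \neq f \in R_D$, then $(D, v(f))$ lies in the cone spanned by $\Gamma$.
\end{Lem}
\begin{proof}
Let $R' \subset \bigoplus_{D \geq 0} R_D$ be the subalgebra generated by the homogeneous coordinates. Call a monomial in these coordinates {\it standard} if it is not divisible by any $c^1_\alpha M^1_\alpha$. Using $F_\alpha = 0$ to eliminate $c^1_\alpha M^1_\alpha$ lowers the total degree in the variables $c^1$. So the standard monomials span $R'$.

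We claim that a standard monomial is determined by its degree and its value. The value gives the exponents of the $\epsilon$'s. The degree then gives $p_\alpha + p'_\alpha$, where $p_\alpha$ and $p'_\alpha$ are the exponents of $c^0_\alpha$ and $c^1_\alpha$. The value also gives $r_{i\alpha} + \nu_{\alpha i} p_\alpha$, where $r_{i\alpha}$ is the exponent of $u_{i\alpha}$. Being standard means that $p'_\alpha = 0$ or that $r_{i\alpha} < \nu_{\alpha i}$ for some $i$. Hence
$$p_\alpha = \min\Big( p_\alpha + p'_\alpha,\ \min_{i:\, \nu_{\alpha i} > 0} \Big\lfloor \frac{r_{i\alpha} + \nu_{\alpha i} p_\alpha}{\nu_{\alpha i}} \Big\rfloor \Big).$$
This determines $p_\alpha$, $p'_\alpha$ and $r_{i\alpha}$, and the degree determines the exponents of the $u_{i0}$. The claim follows. Consequently the degree and value of any nonzero homogeneous element of $R'$ are those of a standard monomial, and lie in $\Gamma$.

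The homogeneous coordinates generate the bundles $H_i$ and $H_\alpha$, so $\bigoplus_{D \geq 0} R_D$ is a finite $R'$-module. Its homogeneous elements are polynomials on the chart, so they are fractions of elements of $R'$. Hence there is a nonzero homogeneous $g \in R'$ with $g f^k \in R'$ for all $k$. Thus $(\deg g, v(g)) + k(D, v(f)) \in \Gamma$ for all $k$. Divide by $k$ and let $k \to \infty$.
\end{proof}

\subsection{Involutions preserving the valuation}
\begin{Prop} \label{prop-involution}
For each $i \in I$ there is a vector $\theta_i \in \ZZ^{\dim X}$ with the following property. For every $m \in \ZZ^I$ there is an isomorphism $R_{D(m)} \to R_{D(s_i m)}$ which adds $d_i(m)\theta_i$ to the value of each nonzero element.
\end{Prop}
\begin{proof}
Put $r = |\cA_i| - 1$. At a point of $X$, freeze all the variables except $u_i \in \kk^{r+2}$. The equations in $\cA_i$ become $r$ linear forms and one quadratic form $Q$, all vanishing at $u_i$. Let $X^\circ \subset X$ be the open set where the linear forms are independent and $Q$ does not vanish identically on the plane they define.

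The complement of $X^\circ$ has codimension at least $2$. To see this, work on a fiber of $X \to \prod_j \PP_j$. There the $F_\alpha$ vary independently, and freezing the other variables is a linear surjection onto the linear or quadratic forms vanishing at $u_i$. Now $r$ vectors in a space of dimension $r+1$ are dependent in codimension $2$. For a quadratic form vanishing at $u_i$, vanishing on a given plane through $u_i$ is two linear conditions.

On $X^\circ$, replace $u_i$ by the second zero of $Q$ in the plane and keep all other variables. This defines an involution $\sigma$ of $X^\circ$. Explicitly, the maximal minors of the linear forms give a bivector $\omega \neq 0$, which we can write as $u_i \wedge z$. If $B$ is the polar form of $Q$, the second zero is
$$u_i' = Q(z) u_i - B(u_i, z) z.$$
This vector does not depend on the choice of $z$ and is nowhere zero on $X^\circ$. It is homogeneous of degree $2$ in $\omega$, $1$ in $Q$ and $-1$ in $u_i$. With \eqref{equ-cartan} this gives, on $X^\circ$,
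$$\sigma^* H_i = -H_i + \sum_{\alpha \in \cA_i} \frac{2}{\nu_{\alpha i}} \Big( H_\alpha + \sum_{j \neq i} \nu_{\alpha j} H_j \Big) = H_i + D(\rho_i).$$
The other hyperplane bundles are fixed, so $\sigma^* D(m) = D(s_i m)$. Sections extend across codimension $2$, and we obtain an isomorphism $R_{D(m)} \to R_{D(s_i m)}$. In our trivializations it is $f \mapsto (u'_{i0})^{d_i(m)} (f \circ \sigma)$. Put $\theta_i = v(u'_{i0})$.

It remains to show that $v(f \circ \sigma) = v(f)$. Let $\eta$ be the generic point of the subspace $\{\epsilon = 0\}$ of the chart. At $\eta$ the equation $\alpha \in \cA_i$ reads
$$c^0_\alpha u_{i0}^{\nu_{\alpha i}} + b_\alpha u_{i\alpha}^{\nu_{\alpha i}} = 0, \qquad b_\alpha \neq 0.$$
So $\eta \in X^\circ$, and along this subspace $\sigma$ multiplies $u_{iQ_i}$ by $-1$ and fixes the other coordinates. Also $\sigma$ fixes each function $\epsilon_{\alpha M}$. Write $f = \sum_\kappa \epsilon^\kappa f_\kappa(u)$. For $f_\kappa \neq 0$, the function $f_\kappa \circ \sigma$ is a unit at $\eta$, and its restriction to $\{\epsilon = 0\}$ has the same monomials as $f_\kappa$. The $\epsilon$'s come first in the order, so $v(f_\kappa \circ \sigma) = v(f_\kappa)$. The terms $\epsilon^\kappa (f_\kappa \circ \sigma)$ have distinct values, and therefore $v(f \circ \sigma) = v(f)$.
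\end{proof}

Let $S_X = \{(m, v(f)) \mid m \in \ZZ^I,\ 0 \neq f \in R_{D(m)}\}$.

\begin{Th} \label{th-semigroup} ~
\begin{enumerate}
\item If $R_{D(m)} \neq 0$ then $m \in Z$.
\item For each $w \in W$ there is a rational polyhedral cone $C_w \subset V \times \RR^{\dim X}$ projecting onto $wK$. It contains all points of $S_X$ lying over $wK$, and each of its rational points has a positive multiple in $S_X$.
\end{enumerate}
\end{Th}
\begin{proof}
(1) Restricting a nonzero section to the generic fiber of $X \to \prod_j \PP_j$ shows that the coefficient $2m_i$ of $H_{\mathrm{Lin}_i}$ is nonnegative. By Proposition \ref{prop-involution} the same applies to every $wm$.

(2) For $w = 1$, take the cone of all $(m, \lambda)$ such that $m \in K$ and $(D(m), \lambda)$ lies in the cone of $\Gamma$. It has the stated properties by Lemma \ref{lem-nef}, since every element of $\Gamma$ is realized by a monomial. The linear involutions $(m, \lambda) \mapsto (s_i m, \lambda + d_i(m)\theta_i)$ preserve $S_X$ by Proposition \ref{prop-involution}. Applying them to $C_1$ gives the cones $C_w$.
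\end{proof}

\begin{Cor} \label{cor-fg}
Let $B \subset V$ be a linear subspace disjoint from $\Lambda$. Let $C \subset \RR^s$ be a rational polyhedral cone and let $\pi: \ZZ^s \to \ZZ^I \cap B$ be a linear map. Then the algebra $\bigoplus_{\kappa \in C \cap \ZZ^s} R_{D(\pi\kappa)}$ and its value semigroup $\{(\kappa, v(f))\}$ are finitely generated.
\end{Cor}
\begin{proof}
By Proposition \ref{prop-criterion}(1) and Theorem \ref{th-semigroup}, the semigroup is contained in finitely many rational polyhedral cones $\{(\kappa, \lambda) \mid \kappa \in C,\ (\pi\kappa, \lambda) \in C_w\}$, each of which is spanned by finitely many of its elements. Apply Lemma \ref{lem-fg} and the discussion preceding it.
\end{proof}

\section{Counter machines and hyperplane sections} \label{sec-machine}
We now choose the paired matrix. Configurations of a machine will be linear forms on $V$, and each move will be carried out by a block of reflections.

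\subsection{The graph of a machine}
A {\it counter machine} has finitely many labels and finitely many counters with values in $\ZZ_{\geq 0}$. Each label other than the halting label carries one of two instructions:
\begin{itemize}
\item[-] increment a given counter and go to a given label;
\item[-] if a given counter is zero go to one label, and otherwise decrement it and go to another.
\end{itemize}
Let $\cH \subset \ZZ_{\geq 0}$ be recursively enumerable. There is a counter machine which, started at a label $q_0$ with first counter $n$ and the other counters zero, halts if and only if $n \in \cH$ (\cite[Chap. 11]{Min}). We may assume $q_0$ is not the halting label. We add one more counter, the {\it clock}, which starts at zero and is incremented before each instruction.

We store the counters in a vector $z = (z_0, z_1, \ldots, z_{p-1}) \in \ZZ^p$, $p \geq 3$. Here $z_0 = 1$, and $z_a = 4^k$ when the $a$-th counter equals $k$.

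The program is recorded in a finite graph. Each edge $e$ has a tail, a head, a linear map $J_e$ of $\ZZ^p$, a linear form $\gamma_e$ and a modulus $\mu_e$. It is meant to connect the vector $J_e z$ at the tail with the vector $z$ at the head, provided that $\gamma_e(z) \in \mu_e \ZZ$. We use two pieces.
\begin{itemize}
\item[-] A {\it test} of the counter $a$ is one edge with $J_e = \mathrm{id}$, $\gamma_e = z_a - z_0$ and $\mu_e = 4$.
\item[-] A {\it decrement} of the counter $a$ is a directed path of two edges through a new {\it middle} vertex. For both edges, $J_e$ doubles $z_a$ and fixes the other coordinates, and $\gamma_e = z_a$. The first edge has modulus $2$ and the second has modulus $1$.
\end{itemize}
An {\it increment} from $q$ to $q'$ is a decrement from $q'$ to $q$, executed backwards.

Start with the labels as vertices. For each non-halting label $q$, add an increment of the clock from $q$ to a new vertex $q^+$. According to the instruction at $q$, add either an increment, or a test and a decrement, from $q^+$ to the next labels. The resulting graph has no loops and no multiple edges.

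A vector $z$ is {\it allowed} at a vertex if $z_0 = 1$ and its other coordinates lie in $\{1, 4, 16, \ldots\}$, with one exception: at the middle vertex of a piece acting on the counter $a$, we require $z_a \in \{2, 8, 32, \ldots\}$ instead.

\subsection{States and moves}
Let $\cE$ be the direct sum of copies of $\RR^p$ indexed by the vertices. Write $[q,z]$ for the vector $z$ in the copy at $q$.

Let $e$ be an edge with tail $q$ and head $q'$. The form $t_1 = \gamma_e + 4(z_0 + \cdots + z_{p-1})$ is primitive and has positive coefficients. Complete it to a basis $t_1, \ldots, t_p$ of the lattice dual to $\ZZ^p$. After adding multiples of $t_1$, all these forms have positive coefficients. Let $\beta_1, \ldots, \beta_p$ be the dual basis. For $0 \leq a \leq p$ put
$$x(e,a,z) = \sum_{b \leq a} t_b(z)\, [q', \beta_b] + \sum_{b > a} t_b(z)\, [q, J_e\beta_b].$$
Thus $x(e,0,z) = [q, J_e z]$ and $x(e,p,z) = [q', z]$.

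A {\it state} is either a vector $[q,z]$ with $z$ allowed at $q$, or a vector $x(e,a,z)$ with $0<a<p$ and $z$ allowed at the head of $e$. A {\it step} is a symbol $\tau = (e,a)$ with $1 \leq a \leq p$. Let $\cT$ be the set of steps, and put
$$\partial_\tau = [q', \beta_a] - [q, J_e \beta_a], \qquad \mu_\tau = \begin{cases} \mu_e & \text{if } a = 1, \\ 1 & \text{if } a > 1. \end{cases}$$
A state is {\it at an end of} $\tau$ if it has the form $x(e,a-1,z)$ or $x(e,a,z)$ for some $z \geq 0$.

Define a symmetric bilinear form $g$ on $\cE$ by $g([q, J_e\beta_a], [q', \beta_b]) = \delta_{ab}$ for each edge, and by zero between the copies at equal or non-adjacent vertices. The form $2g$ is integral, because each $2J_e^{-1}$ is. For two steps of the same edge we have $g(\partial_\tau, \partial_\upsilon) = -2\delta_{\tau\upsilon}$. Put
$$t_\tau(x) = g(\partial_\tau, x).$$
This equals $t_a(z)$ at $x(e,a-1,z)$ and $-t_a(z)$ at $x(e,a,z)$. Hence the map $x \mapsto x + t_\tau(x)\partial_\tau$ exchanges these two vectors. If $x$ is a state at an end of $\tau$ and $t_\tau(x) \in \mu_\tau\ZZ$, we call $x \mapsto x + t_\tau(x)\partial_\tau$ a {\it move along} $\tau$.

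\begin{Lem} \label{lem-moves}
Let $x$ be a state at an end of $\tau$, and put $t = t_\tau(x)$. Then $2t$ is a nonzero integer, and $|x|/|t|$ is bounded independently of $x$. Either $t \in \mu_\tau\ZZ$ and the move leads to a state, or $2t \notin \mu_\tau\ZZ$.
\end{Lem}
\begin{proof}
The first assertions hold because $2z$ is integral, $z \geq 0$, and $t_a$ has positive coefficients. If $a > 1$, then $z$ is allowed at the head and $\mu_\tau = 1$, so there is nothing more to check. Let $a = 1$. Then $t_1(z) \equiv \gamma_e(z)$ modulo $\mu_e$. Let $c$ be the counter concerned.

For a test, $\gamma_e(z) = z_c - 1$ is either zero or odd. For the first edge of a decrement, $z_c$ is either $1/2$, in which case $2t$ is odd, or it lies in $\{2, 8, 32, \ldots\}$. In the latter case $t$ is even, and $z$ and $J_e z$ are allowed at the head and tail respectively. For the second edge, $z$ and $J_e z$ are always allowed and $t$ is an integer.
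\end{proof}

The states and moves form an undirected graph of finite valence. The initial state for the input $n$ is
$$x_n = [q_0, (1, 4^n, 1, \ldots, 1)] = x' + 4^n x'',$$
where $x'$ and $x''$ are fixed linearly independent vectors.

\begin{Lem} \label{lem-tree}
If $n \notin \cH$, there is an infinite sequence of moves starting at $x_n$ in which consecutive moves are along different steps. If $n \in \cH$, there is no such sequence.
\end{Lem}
\begin{proof}
Orient the moves in the direction of execution. By the proof of Lemma \ref{lem-moves}, a test can be entered from its tail exactly when the counter is zero, and a decrement exactly when it is positive. An increment can always be executed, and a piece which has been entered in the direction of execution can be completed. So each state has at most one outgoing move, and the directed path from $x_n$ simulates the machine. This proves the first assertion.

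If the machine halts, this path ends at a state with no outgoing move. Every state in the connected component of $x_n$ then flows to that state, and the component is a tree. Along a directed path, consecutive visits to labels are a bounded number of moves apart, and the clock increases between them. So directed paths in the component have bounded length, and the tree is finite. A finite tree has no infinite walk without backtracking.
\end{proof}

\subsection{The Cartan matrix of a machine}
For $\tau = (e,a)$, let $\cE_\tau$ be the span of the vectors $[q, J_e\beta_b]$ with $b \geq a$ and $[q', \beta_b]$ with $b \leq a$. It contains $\partial_\tau$ and all states at the ends of $\tau$. Let $\Omega_\tau$ be the closure of the set of unit vectors $x/|x|$, where $x$ runs over the states which are not at an end of $\tau$.

\begin{Lem} \label{lem-generic}
Among the linear forms on $\cE$ vanishing on $\cE_\tau$, those with no zero on $\Omega_\tau$ form a dense open set.
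\end{Lem}
\begin{proof}
Every point of $\Omega_\tau$ is proportional to some $[q'', z]$ or $x(e', a', z)$, in a position which is not an end of $\tau$, where $z \neq 0$ and each coordinate of $z$ is $0$ or an integer power of $2$. So $\Omega_\tau$ is countable and compact.

All the forms $t_b$, for all edges, are positive on nonzero vectors $z \geq 0$. If the position lies on $e$, the point therefore has a nonzero coefficient on one of the basis vectors omitted from $\cE_\tau$. Otherwise it has a nonzero component at a vertex other than $q$ and $q'$, since the graph has no multiple edges. So $\Omega_\tau \cap \cE_\tau = \emptyset$. The forms to be excluded thus make up a closed set which is a countable union of proper subspaces.
\end{proof}

Choose a rational form $\varphi_\tau$ in this open set for each $\tau$. There is an edge not incident to $q_0$, and for its steps the values $\varphi_\tau(x')$ and $\varphi_\tau(x'')$ are unconstrained. We arrange that for three of its steps the vectors $(\varphi_\tau(x'), \varphi_\tau(x''))$ positively span $\RR^2$.

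Let $\zeta$ be the form on $\cE$ with $\zeta([q,z]) = z_0$. It vanishes on every $\partial_\tau$ and equals $1$ on every state. Put
$$h_\tau = \varphi_\tau - \mu_\tau \zeta.$$
We multiply all the $\varphi_\tau$ by a large and sufficiently divisible integer. By compactness of the sets $\Omega_\tau$, the following then hold.
\begin{enumerate}
\item[(P1)] $h_\tau(\partial_\upsilon) \in 4\ZZ$ for all $\tau, \upsilon$, and $h_\tau(\partial_\tau) = 0$.
\item[(P2)] If $x$ is a state at an end of $\tau$, then $h_\tau(x) = -\mu_\tau$.
\item[(P3)] For any other state, $|h_\tau(x)| \geq |x| + 4|t_\tau(x)|$.
\item[(P4)] The vectors $(h_\tau(x'), h_\tau(x''))$, $\tau \in \cT$, positively span $\RR^2$.
\end{enumerate}

Let $N$ be a large even integer. All the data above are independent of $N$. Let $I = \cT \times \{+,-\}$, put $a_{ii} = -2$ and $a_{\tau+,\tau-} = 2$, and for $\tau \neq \upsilon$ and signs $\varepsilon, \eta$ put
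$$a_{\tau\varepsilon, \upsilon\eta} = N + (1 + \varepsilon\eta)\, g(\partial_\tau, \partial_\upsilon) + \frac{\varepsilon}{2} h_\upsilon(\partial_\tau) + \frac{\eta}{2} h_\tau(\partial_\upsilon).$$
This matrix is symmetric and integral, and the entries with $\varepsilon \neq \eta$ are even. So it is paired once $N$ is large, and $N_0 = N + O(1)$.

For $x \in \cE$ define a linear form $\ell_x$ on $V$, depending linearly on $x$, by
$$\ell_x(\rho_{\tau\pm}) = h_\tau(x) \pm 2t_\tau(x).$$
The matrix was chosen so that
\begin{equation} \label{equ-rows}
a_{\tau+, j} - a_{\tau-, j} = \ell_{\partial_\tau}(\rho_j) \qquad \text{for all } j \in I.
\end{equation}
For $j$ outside the pair $\tau$ this is immediate, and for $j = \tau\pm$ both sides equal $\mp 4$. It follows that
\begin{equation} \label{equ-definite}
\langle \rho_{\tau+} - \rho_{\tau-},\, \rho_{\upsilon+} - \rho_{\upsilon-} \rangle = 4g(\partial_\tau, \partial_\upsilon).
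\end{equation}
Taking the steps of one edge, we see that $\langle \cdot, \cdot \rangle$ is definite on a subspace of dimension $p \geq 3$.

\subsection{Blocks of reflections}
Let $i_1, \ldots, i_k$, $k \geq 1$, be an alternating word in the pair $\tau$, with $i_1 = \tau\varepsilon$. For a state $x$ put
$$\ell = \ell_x \circ s_{i_1} \circ \cdots \circ s_{i_k}, \qquad \Sigma = k\,\big(2\varepsilon t_\tau(x) + k h_\tau(x)\big).$$

\begin{Prop} \label{prop-block}
If $N$ is large enough, the following hold for all states and all such words.
\begin{enumerate}
\item If $\Sigma = 0$, there is a move $x \mapsto \tilde{x}$ along $\tau$, and $\ell = \ell_{\tilde{x}}$. Every move arises in this way from some word.
\item If $\Sigma \neq 0$, then $\ell(m)/\Sigma > 0$ for every nonzero $m \geq 0$ such that $d_j(m) \leq 0$ for some $j$ outside the pair $\tau$.
\end{enumerate}
\end{Prop}
\begin{proof}
Write $t = t_\tau(x)$ and $h = h_\tau(x)$. Composing a linear form with $s_i$ adds $a_{ij}c$ to its value on $\rho_j$, where $c$ is its value on $\rho_i$. Let $c_1, \ldots, c_k$ be the successive numbers $c$ for our word. The sum of the values on $\rho_{\tau+}$ and $\rho_{\tau-}$ stays equal to $2h$, so $c_{l+1} = c_l + 2h$. Hence
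$$c_l = 2\varepsilon t + (2l-1)h, \qquad c_1 + \cdots + c_k = \Sigma.$$
Put $\Theta = \frac{\varepsilon}{2}(c_1 - c_2 + c_3 - \cdots)$. Then $\Theta = -\varepsilon kh/2$ if $k$ is even, and $\Theta = \varepsilon\Sigma/(2k)$ if $k$ is odd. By \eqref{equ-rows},
\begin{equation} \label{equ-block}
\ell(\rho_j) = \ell_{x + \Theta\partial_\tau}(\rho_j) + \Sigma \cdot \frac{a_{\tau+,j} + a_{\tau-,j}}{2}.
\end{equation}
The last fraction is $0$ for $j$ in the pair $\tau$, and $N + O(1)$ for all other $j$.

Suppose $x$ is not at an end of $\tau$. By (P3), $|\Sigma| \geq k^2|h|/2$. So $\Sigma \neq 0$, $|x| \leq 2|\Sigma|$ and $|\Theta| \leq |\Sigma|$.

Suppose $x$ is at an end of $\tau$, so that $\Sigma = k(2\varepsilon t - k\mu_\tau)$. If $\Sigma = 0$ then $2t \in \mu_\tau\ZZ$, so $t \in \mu_\tau\ZZ$ by Lemma \ref{lem-moves}. Then $k = 2|t|/\mu_\tau$ is even and $\Theta = t$, and \eqref{equ-block} gives $\ell = \ell_{x + t\partial_\tau}$. Conversely, given a move, take $k = 2|t|/\mu_\tau$ and let $\varepsilon$ be the sign of $t$. This proves (1). If $\Sigma \neq 0$, its two factors are nonzero integers, so each has absolute value at most $|\Sigma|$. Since $\mu_\tau \leq 4$, we get $2|t| \leq 5|\Sigma|$ and $|\Theta| \leq 2|\Sigma|$.

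By Lemma \ref{lem-moves}, in all cases with $\Sigma \neq 0$ the ratio $|x + \Theta\partial_\tau|/|\Sigma|$ is therefore bounded by a constant independent of $x$, the word and $N$. So there is a constant $C$, independent of the same data, such that $\ell(\rho_j)/\Sigma \geq -C$ for $j$ in the pair and $\ell(\rho_j)/\Sigma \geq N - C$ otherwise. Take $N > 2C$. For $m$ and $j$ as in (2), \eqref{equ-dominant} gives
$$\ell(m)/\Sigma \geq (N - C)m_j - C(m_{\tau+} + m_{\tau-}) \geq (N - 2C)m_j > 0. \qedhere$$
\end{proof}

\begin{Ex}
If $\mu_\tau = 1$ and $t = 2$, the values on the pair are $(3,-5)$. The numbers $c_l$ are $3, 1, -1, -3, \ldots$, and $\Sigma$ vanishes exactly for the word of length $4$. If $\mu_\tau = 4$ and $t = 3$, they are $2, -6, -14, \ldots$, and $\Sigma$ never vanishes. In this way a block tests a congruence.
\end{Ex}

There is a constant $C_1$, independent of $N$, such that a move multiplies $|x|$ by at most $C_1$. We now fix $N$ so large that Proposition \ref{prop-block} holds and $N_0 > 4C_1$. Put
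$$\ell' = \ell_{x'}, \qquad \ell'' = \ell_{x''}, \qquad B_n = \ker(\ell' + 4^n\ell'') = \ker \ell_{x_n}.$$

\begin{Th} \label{th-machine} ~
\begin{enumerate}
\item If $n \in \cH$, then $B_n \cap \Lambda = \emptyset$.
\item If $n \notin \cH$, there is $\xi \in B_n \cap \Lambda$ with $\ell''(\xi) > 0$ and $\inf_w \hgt(w\xi) = 0$.
\end{enumerate}
\end{Th}
\begin{proof}
(1) Suppose $\xi \in B_n \cap \Lambda$ and fix an infinite descent of $\xi$. Assume that at the beginning of some block the current vector $m$ satisfies $\ell_x(m) = 0$ for a state $x$. This holds at the first block, with $x = x_n$. Let $\tau$ be the pair of the block.

The block is finite. Otherwise $m$ would be a positive multiple of $\delta_\tau$ by Lemma \ref{lem-descent}(2), whereas $\ell_x(\delta_\tau) = 2h_\tau(x) \neq 0$ by (P2) and (P3).

Let $\tilde{m}$ be the vector at the end of the block, and let $\ell$ be as in Proposition \ref{prop-block}. Then $\ell(\tilde{m}) = \ell_x(m) = 0$. The next letter $j$ lies outside the pair and satisfies $d_j(\tilde{m}) \leq 0$. So $\Sigma = 0$, and $\ell = \ell_{\tilde{x}}$ for a move $x \mapsto \tilde{x}$ along $\tau$. Continuing, we obtain an infinite sequence of moves from $x_n$ in which consecutive steps differ. This contradicts Lemma \ref{lem-tree}.

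(2) Take the infinite directed path of moves starting at $x_n$. Concatenate the words given by Proposition \ref{prop-block}(1) to get an infinite word $i_1, i_2, \ldots$. Fix $m \in K^\circ$, rescale the vectors $s_{i_1} \cdots s_{i_k}m$ to have height $1$, and let $\xi \in Z$ be a limit point. By Lemma \ref{lem-two}(2), our word is a descent of $\xi$, so $\xi \in \Lambda$.

Let $\xi^{(k)}$ and $x^{(k)}$ be the vector and the state after $k$ blocks. By Lemma \ref{lem-descent}(1), $\hgt(\xi^{(k)}) \leq (4/N_0)^k$, which tends to $0$. Moreover
$$\ell_{x_n}(\xi) = \ell_{x^{(k)}}(\xi^{(k)}) = O\big((4C_1/N_0)^k\big).$$
Hence $\xi \in B_n$.

Finally, apply the first block to $x_{n+1}$ in place of $x_n$. Both states are at the same end of the first step $\tau$, and $|t_\tau(x_{n+1})| > |t_\tau(x_n)|$ because the forms $t_a$ have positive coefficients. So now $\Sigma > 0$, and Proposition \ref{prop-block}(2) gives $\ell_{x_{n+1}}(\xi) > 0$. Since $\ell_{x_{n+1}} - \ell_{x_n} = 3 \cdot 4^n \ell''$, we conclude that $\ell''(\xi) > 0$.
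\end{proof}

\section{Main result} \label{sec-main}
Let $\cH$ be a nonempty recursively enumerable set. Let $X$ be the variety which Section \ref{sec-var} attaches to the matrix of Section \ref{sec-machine}.

Since $\delta_\tau \in K$ and $\ell_x(\delta_\tau) = 2h_\tau(x)$, property (P4) shows that $(\ell', \ell'')$ maps $K$ onto $\RR^2$. As $K^\circ + K \subset K^\circ$, it also maps $K^\circ$ onto $\RR^2$. Let $V_0$ be its kernel, a rational subspace of dimension $r = |I|-2$. Choose integral vectors $m', m'' \in K^\circ$ which are mapped to $(0,c)$ and $(-c,0)$ respectively, for some $c > 0$. Then
$$m_n = m' + 4^n m'' \in K^\circ \cap B_n, \qquad \ell''(m_n) = c.$$

Since $\cH \neq \emptyset$ and $V_0 \subset B_n$ for all $n$, Theorem \ref{th-machine}(1) gives $V_0 \cap \Lambda = \emptyset$. By compactness, $|\xi|/(|\ell'(\xi)| + |\ell''(\xi)|)$ is bounded on $\Lambda$. For $n \notin \cH$, let $\xi_n$ be the point of Theorem \ref{th-machine}(2), scaled so that $\ell''(\xi_n) = c$. Then $\xi_n - m_n \in V_0$, and $|\xi_n - m_n| \leq C_2 4^n$ with $C_2$ independent of $n$.

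Choose a simplex $\Pi \subset V_0$ with integral vertices $b_0, \ldots, b_r$ which contains the ball of radius $C_2+1$ about $0$ in $V_0$. Put
$$P_n = (m_n + 4^n\Pi) \cap Z.$$
For $n \notin \cH$ this set contains $\xi_n$. By Proposition \ref{prop-criterion}(2) and \eqref{equ-definite},
\begin{equation} \label{equ-not-polytope}
P_n \text{ is not a polytope if } n \notin \cH.
\end{equation}

Let $Y \to X$ be the projective bundle whose tautological bundle $\cO(1)$ has direct image $D(b_0) \oplus \cdots \oplus D(b_r)$. It is smooth, projective and rational. Omitting pull-backs from the notation, put
$$L' = D(m'), \qquad L'' = \cO(1) + D(m''), \qquad L_n = L' + 4^nL''.$$
If $y_0, \ldots, y_r$ are the fiber coordinates, then
\begin{equation} \label{equ-sections}
H^0(Y, kL_n) = \bigoplus_{\substack{\kappa \geq 0 \\ \kappa_0 + \cdots + \kappa_r = 4^nk}} R_{D(km_n + \sum_j \kappa_j b_j)}\, y^\kappa.
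\end{equation}
Over the chart of $X$, setting $y_0 = 1$ gives an affine space in $Y$. We order its coordinates with $y_1, \ldots, y_r$ first, followed by those of $X$, and use the lowest term valuation. Neither $Y$ nor the valuation depends on $n$, and both are defined over the prime field.

\begin{Th}[Main result] \label{th-main}
The line bundles $L_n$ are big, and conditions (a)--(e) of Theorem \ref{THM-main} are equivalent.
\end{Th}
\begin{proof}
We have $m_n \in K^\circ$, and $0$ is an interior point of $\Pi$. So there is $c_0 > 0$ such that, for large $k$ and a positive proportion of the indices $\kappa$ in \eqref{equ-sections}, all coefficients of the corresponding line bundle on $X$ are at least $c_0k$. Its sections then include all polynomials of degree at most $c_0k$ on the chart. Hence $h^0(Y, kL_n)$ grows like $k^{\dim Y}$, and $L_n$ is big.

By \eqref{equ-sections}, $S(L_n)$ consists of the vectors $(k, \kappa_1, \ldots, \kappa_r, v(f))$, where $fy^\kappa$ is a nonzero element of one summand.

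Suppose $n \in \cH$. The vectors $km_n + \sum \kappa_j b_j$ lie in $B_n$, which misses $\Lambda$ by Theorem \ref{th-machine}(1). By Corollary \ref{cor-fg}, $S(L_n)$ is finitely generated. Thus (a) implies (b). Condition (b) implies (c) and (d), and (d) implies (e).

For the remaining implications, consider the points $m_n + \frac{1}{k}\sum_j \kappa_j b_j$ which correspond to nonzero summands in \eqref{equ-sections} with $k > 0$. They lie in $P_n$ by Theorem \ref{th-semigroup}(1). They include every rational point of $P_n$, by Lemma \ref{lem-local} and Theorem \ref{th-semigroup}(2). The rational points are dense in $P_n$, because $P_n$ is convex and has nonempty interior in $m_n + V_0$.

It follows that $P_n$ is the image of the compact set $\Delta(L_n)$ under the affine map
$$(\kappa_1, \ldots, \kappa_r, \lambda) \mapsto m_n + 4^nb_0 + \sum_{j \geq 1} \kappa_j(b_j - b_0).$$
So (e) implies that $P_n$ is a polytope. If (c) holds, we can choose finitely many generators, each lying in one summand of \eqref{equ-sections}, and $P_n$ is the convex hull of the corresponding points. In both cases $n \in \cH$ by \eqref{equ-not-polytope}.
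\end{proof}

\begin{Rem} \label{rem-cone}
Theorem \ref{THM-cone} follows as well. If $n \in \cH$, the convex cone $B_n \cap Z$ is a finite union of polyhedral cones by Proposition \ref{prop-criterion}(1), so it is polyhedral. If $n \notin \cH$, it is not polyhedral by \eqref{equ-not-polytope}.
\end{Rem}

\section{SAGBI bases, degree bounds and very ample line bundles}
\begin{Cor} \label{cor-bound}
Suppose $\cH$ is not recursive. There is no computable function $b(n)$ such that $S(L_n)$ is generated in degrees at most $b(n)$ whenever it is finitely generated.
\end{Cor}
\begin{proof}
The part of $S(L_n)$ in a given degree can be computed by linear algebra over the prime field. Suppose $b$ exists. By Theorem \ref{th-main}, $n \notin \cH$ if and only if some element of $S(L_n)$ is not a sum of elements of degree at most $b(n)$. So the complement of $\cH$ is recursively enumerable, a contradiction.
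\end{proof}

Now let $\kk = \QQ$. Choose an integral vector $m^\circ \in V_0 \cap K^\circ$ so large that $m^\circ + \Pi \subset K^\circ$. Each $D(m^\circ + b_j)$ is very ample on $X$, so $G_0 = \cO(1) + D(m^\circ)$ is very ample on $Y$. The bundles
$$G = G_0 + D(m^\circ) \qquad \text{and} \qquad L_n + 4^nG = 2 \cdot 4^n G_0 + D(m_n)$$
are then very ample too. Let $g_0, g_1$ be sections of $G$ whose divisors have no common component. The equation $z_0g_1 = z_1g_0$ defines a prime divisor $E \subset Y \times \PP^1$, and the line bundle
$$A_n = L_n + 4^nE = (L_n + 4^nG) \boxtimes \cO_{\PP^1}(4^n)$$
is very ample on $Y \times \PP^1$. Let $\gr_E R(A_n)$ be the associated graded of its ring of sections for the order of vanishing along $E$.

\begin{Cor} \label{cor-ample}
The algebra $\gr_E R(A_n)$ is finitely generated if and only if $n \in \cH$.
\end{Cor}
\begin{proof}
The sections of $kA_n$ which vanish to order at least $4^nk - l$ along $E$ form the space
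$$H^0(Y \times \PP^1, kL_n + lE) = H^0(Y, kL_n + lG) \otimes \kk[z_0,z_1]_l,$$
which is zero for $l < 0$. The Rees algebra of the filtration is the sum of these spaces over $k \geq 0$ and $0 \leq l \leq 4^nk$. Decompose it according to the monomials in the $y_j$, $z_0$ and $z_1$. It then takes the form considered in Corollary \ref{cor-fg}, with weights
$$km_n + 2l\,m^\circ + \sum_j \kappa_j b_j \in B_n.$$
If $n \in \cH$, it is therefore finitely generated, and so is its quotient $\gr_E R(A_n)$.

Conversely, the quotient of $\gr_E R(A_n)$ by the ideal of terms with $l > 0$ is $R(L_n)$. If $\gr_E R(A_n)$ is finitely generated, then so is $R(L_n)$, and $n \in \cH$ by Theorem \ref{th-main}.
\end{proof}

\end{document}
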